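\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\sss}{\medskip\noindent\refstepcounter{equation}{\bfseries(\theequation)}\ }

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}
\title[Deformations of varieties with toroidal singularities]{Deformations of Fano and Calabi--Yau varieties with toroidal singularities}
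\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex Fano or Calabi--Yau variety with toroidal singularities. We prove that the deformations of $X$ are unobstructed if $X$ is terminal, in every dimension. In particular, a terminal toric Fano variety can be smoothed to at most one family of Fano manifolds. If $X$ is only smooth in codimension two, obstructions do occur. We show that every generically reduced component of the deformation space is then smooth, and that these components are linear subspaces in a common system of coordinates.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a complex projective variety of dimension $n\geq 3$, and let $\Def(X)$ be the base of its semiuniversal deformation. If $X$ is a Fano or Calabi--Yau manifold, then $\Def(X)$ is smooth, by Nakano vanishing in the first case and by the Bogomolov--Tian--Todorov theorem in the second. This fails for the singular varieties that arise as limits of such manifolds. Gross found obstructed Calabi--Yau varieties with canonical singularities \cite{Gr1,Gr2}, and there are toric Fano varieties for which $\Def(X)$ is reducible or non-reduced \cite{KP,Pe}. The basic local examples are isolated Gorenstein toric singularities, whose deformation spaces were computed by Altmann \cite{Al}.

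For terminal threefolds there are no obstructions, by theorems of Namikawa \cite{Na1,Na2} and Sano \cite{Sa2}. It is natural to ask what happens in higher dimensions. A terminal threefold singularity is a cyclic quotient of an isolated hypersurface singularity, but nothing of the kind holds for $n\geq 4$, even in the toric case. For instance, the cone over the Segre embedding of $(\mathbb{P}^1)^3$ is terminal and Gorenstein, and it is not a complete intersection.

Two kinds of results are available in all dimensions. The first concerns rigidity. A terminal $\Q$-factorial toric Fano variety has no non-trivial deformations \cite{dFH}, and Totaro showed that it suffices to assume smoothness in codimension two and $\Q$-factoriality in codimension three \cite{To}. The second concerns local complete intersections. Friedman and Laza proved unobstructedness for Calabi--Yau varieties with $1$-Du Bois local complete intersection singularities \cite{FL}; see also \cite{Fr} for isolated singularities. These results leave out the terminal toric Fano varieties that deform and are not local complete intersections. Such varieties occur in mirror symmetry as Batyrev's small toric degenerations \cite{Ba,BCKS}.

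Our main result, Theorem \ref{thm-main}, settles the question for toroidal singularities: {\em a terminal Fano or Calabi--Yau variety with toroidal singularities has unobstructed deformations}. As far as we know, this is new already for toric Fano varieties of dimension $n\geq 4$. It follows that a small toric degeneration determines the deformation type of its smoothing, and that the K-moduli stack is smooth at its terminal toric points (Corollaries \ref{cor-smoothing} and \ref{cor-K}).

The proof adapts the method of Du Bois and Jarraud \cite{DJ}, in the form used by Friedman and Laza, and applies it to a cyclic cover, as was done for smooth varieties in \cite{KKP,Ia,Sa1}. Outside the complete intersection case, K\"ahler differentials need not be flat in a family and need not compute the Hodge filtration. The point is that, by Serre duality, only their cohomology in degrees $\geq n-2$ is relevant, and this cohomology does not see subsets of codimension four.

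In Section \ref{sec-comp} we drop the assumption that $X$ is terminal and only ask that it be smooth in codimension two. Using periods over cycles in the smooth locus, we embed $\Def(X)$ in its tangent space so that every generically reduced component, and in particular every smoothing component, becomes a linear subspace (Theorem \ref{thm-linear}). This is a global counterpart of the linearity of the reduced components in \cite{Al}, and it allows non-isolated singularities. For related results on Calabi--Yau threefolds with nodes and del Pezzo cone points, see \cite{Gr2,Wu}.

Both theorems are proved under a local vanishing condition on the Du Bois complex that is weaker than toroidality; see \eqref{sss-H}. We do not decide the case of arbitrary terminal singularities, and Theorem \ref{thm-linear} says nothing about generically non-reduced components.

\subsection*{Terminology and conventions}
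We work over $\C$ and use the language of \cite{KM} for singularities and index one covers. A projective klt variety $X$ is {\em weak Fano} if $-K_X$ is nef and big, and {\em Calabi--Yau} if $K_X$ is torsion and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. A variety is {\em toroidal} if it is \'etale locally isomorphic to normal toric varieties. A property holds {\em in codimension $c$} if it holds outside a closed subset of codimension at least $c+1$. We abbreviate ``local complete intersection'' to {\em lci}. We view $\Def(X)$ as an analytic germ and write $T^1_X$ for its tangent space. Finally, we set $A_k=\C[t]/(t^{k+1})$.

\section{Anticanonical covers}

\subsection{Subsets of codimension three}
\sss We will pass freely between a variety and its smooth locus, by means of the following standard lemma, which goes back to Schlessinger \cite{Sc}.

\begin{lemma}\label{lemm-depth}
Let $Y$ be a proper Cohen--Macaulay scheme of pure dimension $n$, and let $j:Y^o\to Y$ be an open immersion whose complement $\Sigma$ has codimension at least three. Let $\cG$ be a maximal Cohen--Macaulay sheaf on $Y$.
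\begin{enumerate}
\item For every coherent sheaf $\cF$ and $i\leq 1$, restriction gives an isomorphism $\Ext^i_Y(\cF,\cG)\to \Ext^i_{Y^o}(\cF,\cG)$. In particular, $\Ext^i_{Y^o}(\cF,\omega_Y)$ is dual to $H^{n-i}(Y,\cF)$ for $i\leq 1$.
\item Over a local Artin $\C$-algebra, restriction is an equivalence between flat deformations of $Y$ and flat deformations of $Y^o$. The functor $j_*$ takes flat deformations of $\cG|_{Y^o}$ to flat deformations of $\cG$.
\end{enumerate}
\end{lemma}
\begin{proof}
The local cohomology sheaves $\mathcal{H}^i_\Sigma(\cG)$ vanish for $i\leq 2$. Hence $\Ext^i_\Sigma(\cF,\cG)=0$ for $i\leq 2$, and (1) follows from this and Serre duality. Moreover, $j_*j^*\cG=\cG$ and $R^1j_*j^*\cG=0$. By induction on the length of the base ring, $j_*$ therefore takes a flat deformation of $j^*\cG$ to a flat deformation of $\cG$, and every flat deformation of $\cG$ is the direct image of its restriction. Taking $\cG=\cO_Y$, we get the first assertion of (2).
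\end{proof}

\subsection{Some facts about the Du Bois complex}
\sss \label{sss-DB} For a reduced scheme $Y$ of finite type, we denote by $(\DB_Y^\bullet,F)$ the Du Bois complex and by $\DB_Y^p=\mathrm{Gr}_F^p\DB_Y^\bullet[p]$ its graded pieces \cite{DB,GNPP}. There is a filtered morphism $\Omega_Y^\bullet\to \DB_Y^\bullet$, which is a filtered quasi-isomorphism on the smooth locus. If $Y$ is projective, the composition
$$H^q(Y,\C)\to \HH^q(Y,\Omega_Y^\bullet)\to \HH^q(Y,\DB_Y^\bullet)$$
is an isomorphism, the spectral sequence of $F$ degenerates at $E_1$, and $F$ induces Deligne's Hodge filtration. The sheaves $\mathcal{H}^0(\DB_Y^p)$ are torsion-free \cite{HJ}. If $Y$ has rational singularities, then $\cO_Y\to \DB_Y^0$ is a quasi-isomorphism \cite{Ko}.

\sss \label{sss-pre} Following \cite{SVV}, we call $Y$ {\em pre-$1$-Du Bois} if $\DB_Y^0$ and $\DB_Y^1$ have no cohomology in positive degrees. This condition is \'etale local, and it holds for toric varieties \cite[V.4]{GNPP}. It is preserved by the following operations.
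\begin{enumerate}
\item Taking the product with a smooth variety, by the K\"unneth formula.
\item Taking the quotient $q:Y\to Y/G$ by a finite group, because $\DB^p_{Y/G}=(q_*\DB_Y^p)^G$ \cite[\S5]{DB}.
\item Passing to a general member $H$ of a base point free linear system. Indeed, a hyperresolution of $Y$ restricts to one of $H$. This gives $\DB_H^0=\DB_Y^0\otimes^{L}\cO_H$ and an exact triangle
$$\DB_H^0\otimes\cO_H(-H)\to \DB_Y^1\otimes^{L}\cO_H\to \DB_H^1,$$
in which the first two terms have no cohomology in positive degrees.
\end{enumerate}

\subsection{Construction of the cover}
\sss \label{sss-setup} For the rest of the paper, $X$ denotes a weak Fano or Calabi--Yau variety of dimension $n\geq 3$ that is smooth in codimension two, and $U$ denotes its smooth locus. We fix an integer $m\geq 2$ such that $L=\omega_X^{[-m]}$ is invertible and globally generated. We have
$$H^1(X,\cO_X)=H^2(X,\cO_X)=H^1(X,L)=0.$$
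In the weak Fano case, these statements follow from the base point free theorem and Kawamata--Viehweg vanishing. All the sheaves $\omega_X^{[i]}$ are Cohen--Macaulay \cite[5.25]{KM}. Thus Lemma \ref{lemm-depth} gives
\begin{equation}\label{eq-van}
H^1(U,\cO_U)=H^1(U,\omega_U^{-m})=0.
\end{equation}

\sss \label{sss-H} We say that $X$ satisfies {\em condition} (H) if its local index one covers are pre-$1$-Du Bois. An index one cover of an affine toric variety is toric, so that (H) holds whenever $X$ is toroidal.

Let $s$ be a general section of $L$ and let $D$ be its divisor, which is empty in the Calabi--Yau case. We denote by
$$\pi:Z=\mathrm{Spec}_X\bigoplus_{i=0}^{m-1}\omega_X^{[i]}\to X$$
the $\mu_m$-cover defined by $s:\omega_X^{[m]}\to\cO_X$, and we set $Z^o=\pi^{-1}(U)$. The scheme $Z$ may be disconnected.

\begin{lemma}\label{lemm-cover}
The scheme $Z$ has rational singularities, $Z^o$ is smooth, and $Z\setminus Z^o$ has codimension at least three. If $X$ satisfies {\rm (H)}, then $Z$ is pre-$1$-Du Bois. If the index one covers of $X$ are lci in codimension three, then so is $Z$.
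\end{lemma}
\begin{proof}
By Bertini's theorem, $D\cap U$ is smooth, $(X,(1-\frac1m)D)$ is klt, and $D\setminus U$ has codimension at least four in $X$. Hence $Z^o$ is smooth and $Z$ is klt, so that $Z$ has rational singularities \cite[5.20 and 5.22]{KM}. Over $X\setminus D$, the scheme $Z$ is \'etale locally an index one cover of $X$. This proves the first and the last assertion.

For the second one, we work over an open subset of $X$ where $L$ has a generator $e$, and we write $s=he$. Let $X'$ be the $\mu_m$-cover defined by $e$. It is pre-$1$-Du Bois by (H). Consider
$$Z'=\{(x,w)\in X'\times\mathbb{A}^1\mid w^m=h(x)\}.$$
This is a general member of the base point free linear system spanned by $w^m$ and the functions $s'/e$ with $s'\in H^0(X,L)$. For the action of $\mu_m$ that fixes the summands $\omega_X^{[i]}w^i$, the quotient of $Z'$ is $Z$. Thus the assertion follows from \eqref{sss-pre}.
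\end{proof}

\sss \label{sss-form} We will need the same construction in families. Let $\cU\to B$ be smooth of relative dimension $n$, and let $s$ be a section of $\omega_{\cU/B}^{-m}$ whose zero scheme $\mathscr{D}$ is a divisor smooth over $B$. The associated cover $\pi:\cZ^o\to \cU$ is smooth over $B$ and carries a tautological relative $n$-form $\theta=s^{-1/m}$. Let $\chi$ be the character by which $\mu_m$ acts on $\theta$. We indicate $\chi$-eigenspaces by a subscript. Then we have isomorphisms
\begin{equation}\label{eq-eigen}
\begin{aligned}
\cO_{\cU}&\to (\pi_*\Omega^n_{\cZ^o/B})_\chi, & g&\mapsto g\theta,\\
T_{\cU/B}(-\log \mathscr{D})&\to (\pi_*\Omega^{n-1}_{\cZ^o/B})_\chi, & v&\mapsto \iota_v\theta.
\end{aligned}
\end{equation}
This is clear away from $\mathscr{D}$. Near $\mathscr{D}$, the cover is given in suitable coordinates by $w^m=z_1$, and $\theta$ is a unit times $w^{m-2}dw\wedge dz_2\wedge\cdots\wedge dz_n$. The $\chi$-eigenforms of degree $n-1$ are generated by $w^{m-1}dz_2\wedge\cdots\wedge dz_n$ and by the forms obtained from $\theta$ by omitting one $dz_i$ with $i\geq 2$. Up to units, these are the contractions of $\theta$ with $z_1\partial_1,\partial_2,\ldots,\partial_n$.

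\section{Unobstructed deformations}

\subsection{Lifting cohomology classes}
\sss In this subsection, $Z$ can be any projective scheme of pure dimension $n\geq3$ that has rational singularities, is pre-$1$-Du Bois, and is lci in codimension three. We assume given a smooth open subscheme $Z^o$ whose complement has codimension at least three. We denote by $W$ the locus where $Z$ is not lci. Then
\begin{equation}\label{eq-W}
H^q(Z,\cF)=0\quad\text{for $q\geq n-3$ and every coherent sheaf $\cF$ supported on $W$.}
\end{equation}
Let $Z_k$ be a flat deformation of $Z$ over $A_k$. For $j\leq k$, we write $Z_j$ for its restriction to $A_j$ and $Z_j^o$ for the open subscheme supported on $Z^o$. We set $\cO_j=\cO_{Z_j}$ and $\Omega_j^p=\Omega^p_{Z_j/A_j}$. We denote by $C_j$ the complex $d:\cO_j\to\Omega^1_j$, placed in degrees $0$ and $1$. It receives a morphism from the constant sheaf $A_j$.

\begin{lemma}\label{lemm-compare}
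The map $H^q(Z,\C)\to \HH^q(Z,C_0)$ is surjective for $q\geq n-1$.
\end{lemma}
\begin{proof}
On $Z\setminus W$, the sheaf $\Omega^1_Z$ has projective dimension at most one. Since $Z$ is smooth in codimension two, $\Omega^1_Z$ is reflexive there. The sheaf $\mathcal{H}^0(\DB_Z^1)$ is torsion-free and agrees with $\Omega^1_Z$ on $Z^o$. Hence the kernel and cokernel of
$$\Omega^1_Z\to \mathcal{H}^0(\DB^1_Z)\cong\DB_Z^1$$
are supported on $W$. By \eqref{eq-W}, this morphism induces an isomorphism on cohomology in degrees $\geq n-2$. As $\cO_Z\cong \DB^0_Z$, the five lemma shows that
$$\HH^q(Z,C_0)\to \HH^q(Z,\DB^\bullet_Z/F^2)=H^q(Z,\C)/F^2$$
is an isomorphism for $q\geq n-1$. Its composition with the map in the statement is the natural projection.
\end{proof}

\begin{lemma}\label{lemm-lift}
The reduction map $H^q(Z,\Omega^1_k)\to H^q(Z,\Omega^1_0)$ is surjective for $q\geq n-2$.
\end{lemma}
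\begin{proof}
We first recall the argument of \cite{DJ}. By \eqref{sss-DB}, the map $H^i(Z,\C)\to H^i(Z,\cO_0)$ is surjective for all $i$. Using the exact sequences
$$0\to \cO_{j-1}\xrightarrow{\,t\,}\cO_j\to\cO_0\to 0$$
and induction on $j$, we see that $H^i(Z,A_j)\to H^i(Z,\cO_j)$ is surjective. We also see that the kernel of $H^i(Z,\cO_j)\to H^i(Z,\cO_0)$ is the image of $H^i(Z,tA_j)$.

Now consider the exact sequences
$$\HH^q(Z,C_j)\to H^q(Z,\cO_j)\to H^q(Z,\Omega^1_j)\xrightarrow{\,u_j\,}\HH^{q+1}(Z,C_j)\to H^{q+1}(Z,\cO_j).$$
The first arrow is surjective by the above, so that $u_j$ is injective. Let $x$ be an element of $H^q(Z,\Omega_0^1)$. By Lemma \ref{lemm-compare}, $u_0(x)$ is the image of a class $c\in H^{q+1}(Z,\C)$. The image of $c$ in $H^{q+1}(Z,\cO_k)$ reduces to zero in $H^{q+1}(Z,\cO_0)$. It is therefore also the image of a class $c'\in H^{q+1}(Z,tA_k)$. It follows that the image of $c-c'$ in $\HH^{q+1}(Z,C_k)$ is of the form $u_k(x')$. The reduction of $x'$ has the same image under $u_0$ as $x$, and hence is equal to $x$.
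\end{proof}

\begin{prop}\label{prop-lift}
For $k\geq 1$, the reduction map
$$H^1(Z_k^o,\Omega_k^{n-1})\to H^1(Z_{k-1}^o,\Omega_{k-1}^{n-1})$$
is a surjection of finite-dimensional vector spaces.
\end{prop}
\begin{proof}
Away from $W$, the scheme $Z_k$ is lci over $A_k$. Locally, the Jacobian matrix presents $\Omega_k^1$ as the cokernel of a map of free modules that is injective modulo $t$. Thus $\Omega^1_k$ is flat over $A_k$ away from $W$, and in the exact sequence
$$\Omega^1_{k-1}\xrightarrow{\,t\,}\Omega^1_k\to\Omega^1_0\to 0$$
the kernel of the first arrow is supported on $W$. By \eqref{eq-W}, we obtain an exact sequence of cohomology groups on $Z$,
$$H^{n-2}(\Omega^1_k)\to H^{n-2}(\Omega^1_0)\to H^{n-1}(\Omega^1_{k-1})\to H^{n-1}(\Omega^1_k)\to H^{n-1}(\Omega^1_0).$$
The first and the last arrow are surjective by Lemma \ref{lemm-lift}. If we set $h=\dim H^{n-1}(Z,\Omega^1_0)$, it follows by induction that
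$$\dim_\C H^{n-1}(Z,\Omega_j^1)=(j+1)h\qquad\text{for all } j\leq k.$$

The scheme $Z_j$ is Cohen--Macaulay. Since $A_j$ is Gorenstein, the dualizing sheaf of $Z_j$ over $\C$ is isomorphic to $\Omega^n_j$ on $Z_j^o$. Hence
$$H^1(Z_j^o,\Omega_j^{n-1})=\Ext^1_{Z_j^o}(\Omega^1_j,\Omega^n_j)$$
is dual to $H^{n-1}(Z,\Omega_j^1)$, by Lemma \ref{lemm-depth}. The terms of the exact sequence
$$H^1(Z^o,\Omega_0^{n-1})\xrightarrow{\,t^k\,}H^1(Z^o_k,\Omega_k^{n-1})\to H^1(Z_{k-1}^o,\Omega^{n-1}_{k-1})$$
thus have dimensions $h$, $(k+1)h$ and $kh$. This forces the second arrow to be surjective.
\end{proof}

\subsection{Terminal varieties}
\sss We return to the setting of \eqref{sss-setup}. We will use the $T^1$-lifting theorem of Ran and Kawamata \cite{Ra,Ka}, in the form given in \cite{FM}. Let $\mathsf{F}$ be a functor on local Artin $\C$-algebras that satisfies Schlessinger's conditions (H1)--(H3). Then $\mathsf{F}$ is smooth provided that
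\begin{equation}\label{eq-T1}
\mathsf{F}(A_k[\varepsilon])\to \mathsf{F}(A_{k-1}[\varepsilon])\times_{\mathsf{F}(A_{k-1})}\mathsf{F}(A_k)
\end{equation}
is surjective for all $k\geq 1$, where $\varepsilon^2=0$.

\begin{theorem}\label{thm-main}
Let $X$ be a weak Fano or Calabi--Yau variety of dimension $n\geq3$ that is smooth in codimension two and satisfies {\rm (H)}. If the index one covers of $X$ are lci in codimension three, then $\Def(X)$ is smooth.

In particular, every terminal weak Fano or Calabi--Yau variety of dimension $n\geq 3$ with toroidal singularities has unobstructed deformations.
\end{theorem}
\begin{proof}
Let $\mathsf{F}$ be the deformation functor of the smooth pair $(U,D\cap U)$. It satisfies (H1) and (H2). Its tangent space $H^1(U,T_U(-\log D))$ is finite-dimensional, by \eqref{eq-eigen} and Lemma \ref{lemm-depth}.

Let $(U_k,D_k)$ be a deformation over $A_k$. By \eqref{eq-van}, the line bundles $\cO(D_k)$ and $\omega_{U_k/A_k}^{-m}$ are isomorphic, so that $D_k$ is the divisor of a section of $\omega_{U_k/A_k}^{-m}$ lifting $s$. The associated cover is a deformation $Z_k^o$ of $Z^o$. By Lemma \ref{lemm-depth}, it extends to a flat deformation $Z_k$ of $Z$. Lemma \ref{lemm-cover} allows us to apply Proposition \ref{prop-lift} to $Z_k$. Taking $\chi$-eigenspaces and using \eqref{eq-eigen}, we find that
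$$H^1(U_k,T_{U_k/A_k}(-\log D_k))\to H^1(U_{k-1},T_{U_{k-1}/A_{k-1}}(-\log D_{k-1}))$$
is surjective. These groups classify the extensions of $(U_j,D_j)$ to $A_j[\varepsilon]$ for $j=k$ and $j=k-1$. Thus \eqref{eq-T1} is surjective and $\mathsf{F}$ is smooth.

By \eqref{eq-van}, the section $s$ lifts to every infinitesimal deformation of $U$. Hence $\mathsf{F}$ surjects onto the deformation functor of $U$, which is therefore smooth as well. By Lemma \ref{lemm-depth}, this is the deformation functor of $X$.

Finally, suppose that $X$ is terminal and toroidal. Then $X$ is smooth in codimension two \cite[5.18]{KM} and satisfies (H). Its index one covers are terminal and Gorenstein. Cutting them with $n-3$ general hyperplanes, we obtain terminal Gorenstein threefolds, and these have only hypersurface singularities \cite[5.38]{KM}. Thus the covers are lci in codimension three.
\end{proof}

\begin{cor}\label{cor-smoothing}
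Let $X$ be a terminal weak Fano or Calabi--Yau variety of dimension $n\geq3$ with toroidal singularities. Then the general fibers of any two smoothings of $X$ are deformation equivalent. If $Y$ is such a fiber, then
$$h^1(Y,T_Y)-h^0(Y,T_Y)=\dim T^1_X-h^0(X,T_X).$$
\end{cor}
\begin{proof}
The germ $\Def(X)$ is smooth, so that the complement of the discriminant is connected. This proves the first assertion. By \eqref{sss-setup}, an ample line bundle on $X$ extends uniquely to every deformation. Thus the stack of polarized schemes is smooth at $X$, of dimension $\dim T^1_X-h^0(X,T_X)-1$. It is smooth of the same dimension at $Y$, which proves the second assertion.
\end{proof}

\begin{cor}\label{cor-K}
The K-moduli stack of Fano varieties of dimension $n\geq3$ is smooth at every K-semistable terminal Fano variety $X$ with toroidal singularities. If $X$ is K-polystable, then the K-moduli space is normal with rational singularities at $[X]$.
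\end{cor}
\begin{proof}
We refer to \cite{Xu} for K-moduli. Since the sheaves $\omega_X^{[i]}$ are Cohen--Macaulay, Lemma \ref{lemm-depth} shows that, in every infinitesimal deformation of $X$, the reflexive powers of the relative canonical sheaf are flat and commute with base change. Hence $\Def(X)$ is a versal deformation space for the K-moduli stack, and the first assertion follows from Theorem \ref{thm-main}. If $X$ is K-polystable, then $\mathrm{Aut}(X)$ is reductive and the K-moduli space is \'etale locally the quotient of a smooth affine variety by this group \cite{AHR}. We conclude by Boutot's theorem \cite{Bo}.
\end{proof}

\section{The components of the deformation space}\label{sec-comp}

\subsection{Periods of the smooth locus}
\sss \label{sss-ass} Throughout this section, $X$ is as in \eqref{sss-setup} and satisfies (H). We no longer make any assumption in codimension three. For a flat family $f:\cX\to S$, we denote by $\cU$ the open subscheme where $f$ is smooth. Our first task is to deform $X$ together with the section $s$ over a base of finite type.

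\begin{lemma}\label{lemm-L}
Let $f:\cX\to S$ be a flat projective morphism of schemes of finite type, with fiber $X$ over a point $0\in S$. Over an \'etale neighborhood of $0$, the line bundle $\omega_{\cU/S}^{-m}$ extends to a line bundle $\cL$ on $\cX$. The sheaf $f_*\cL$ is locally free, commutes with base change and generates $\cL$.
\end{lemma}
\begin{proof}
Since $H^2(X,\cO_X)=0$, we may assume that $L$ extends to a line bundle $\cL$ on $\cX$. Set $\cG=(\Omega^n_{\cX/S})^{\otimes m}\otimes\cL$. By \cite[7.7.8]{EGA}, there is a coherent sheaf $N$ on $S$ such that
$$\mathcal{H}om(N,M)=f_*\mathcal{H}om(\cG,f^*M),$$
functorially in the quasi-coherent sheaf $M$. Let $A$ be an Artin quotient of $\cO_{S,0}$. By \eqref{eq-van}, the restriction of $\cG$ to $\cU\times_S\mathrm{Spec}\,A$ is trivial. Using Lemma \ref{lemm-depth}, we see that $\Hom(N,\C)=\C$ and that $\Hom(N,A)\to \Hom(N,\C)$ is surjective. Thus $N$ is free of rank one near $0$.

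A generator of its dual gives a morphism $\cG\to\cO_{\cX}$ that is an isomorphism along $U$. After shrinking $S$, the support of the cokernel has codimension at least three in every fiber. On $\cU$ this support is locally defined by one equation, and so it is disjoint from $\cU$. This proves the first assertion. The second one holds near $0$ because $L$ is globally generated and $H^1(X,L)=0$.
\end{proof}

\sss \label{sss-B} Fix a polarization on $X$, and let $\cM$ be a small open neighborhood of $X$ in the algebraic stack of polarized projective schemes. We may assume that its members are Cohen--Macaulay, smooth in codimension two, and satisfy $H^1(\cO)=H^2(\cO)=0$. The polarization then plays no role in their deformation theory. The extension $\cL$ in Lemma \ref{lemm-L} is unique, being the direct image of $\omega_{\cU/S}^{-m}$. Thus the sheaves $f_*\cL$ define a vector bundle $\cM'\to\cM$, and $(X,s)$ is a point of $\cM'$.

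Since automorphism groups are smooth in characteristic zero, there is a smooth morphism from a pointed scheme of finite type $(B,0)$ to $(\cM',(X,s))$ that is bijective on tangent spaces. The composition $B\to \cM$ is smooth, so that
\begin{equation}\label{eq-product}
(B,0)\cong \Def(X)\times(\C^r,0)
\end{equation}
as analytic germs, for some $r\geq0$. For $b\in B$, we denote by $(X_b,s_b)$ the corresponding pair, by $U_b$ the smooth locus of $X_b$, and by $T(b)$ the space of first order deformations of $(X_b,s_b)$. The map $T_bB\to T(b)$ is surjective for all $b$ and bijective for $b=0$.

We call $b$ {\em good} if the zero scheme $D_b$ of $s_b$ on $U_b$ is a smooth divisor. The point $0$ is good. By Bertini's theorem and the flatness of $B\to \cM'$, so is a general point of every irreducible component of $B$.

Consider the $\mu_m$-cover of $\cU$ defined by the universal section, and let $\cZ^o$ be its open subscheme lying over the locus where this section has no zero or has a relatively smooth zero divisor. Then $\cZ^o\to B$ is smooth and carries the form $\theta$ from \eqref{sss-form}. Its fiber $Z_b^o$ over a good point $b$ is the full cover of $U_b$. We set
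$$H_b=H^n(Z^o_b,\C)_\chi,\qquad H=H_0,$$
and we endow these spaces with the Hodge filtration $F$.

\sss \label{sss-period} A first order deformation of $(X_b,s_b)$ is the same as one of $(U_b,s_b)$, by Lemma \ref{lemm-depth}. Suppose that $b$ is good. If we trivialize the deformation of $(U_b,D_b)$ on an affine open cover, we obtain gluing vector fields $v_{ij}$ tangent to $D_b$, and the deformed tautological form reads $(1+\varepsilon g_i)\theta$. With a suitable sign convention, the only conditions on these data are that $(v_{ij})$ is a cocycle and that
$$(g_j-g_i)\theta=d(\iota_{v_{ij}}\theta).$$
Together with \eqref{eq-eigen}, this gives an identification
\begin{equation}\label{eq-Tb}
T(b)=\HH^n(Z_b^o,\Omega^{\geq n-1})_\chi,
\end{equation}
where $\Omega^{\geq n-1}$ is the subcomplex $\Omega^{n-1}\to\Omega^n$ of the algebraic de Rham complex. The inclusion of this subcomplex induces a map $\tau_b:T(b)\to H_b$.

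The analytic relative de Rham complex of $\cZ^o\to B$, restricted to the subset $Z^o$, is a resolution of the constant sheaf with stalk $\cO^{\mathrm{an}}_{B,0}$. The class of $\theta$ is therefore an element of $H\otimes\cO^{\mathrm{an}}_{B,0}$, that is, a germ of an analytic map
$$P:(B,0)\to H.$$
Its coordinates are the periods of $\theta$ over the $n$-cycles of $Z^o$, transported to the nearby fibers. In a first order deformation, the derivative of the class of $\theta$ is represented by the cocycle $(g_i\theta,\iota_{v_{ij}}\theta)$. Thus the differential of $P$ at $0$ is $\tau_0$.

\begin{lemma}\label{lemm-torelli}
For every good point $b$, we have $\dim F^{n-1}H_b\leq \dim T(b)$. Moreover, $\tau_0$ is injective with image $F^{n-1}H$.
\end{lemma}
\begin{proof}
Choose a smooth $\mu_m$-equivariant compactification $\overline{Z}$ of $Z_b^o$ with normal crossings boundary $E$. By \cite{De2}, the composition
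$$\HH^n(\overline{Z},\Omega^{\geq n-1}(\log E))\xrightarrow{\,\alpha\,}\HH^n(Z_b^o,\Omega^{\geq n-1})\to H^n(Z_b^o,\C)$$
is injective with image $F^{n-1}H^n(Z_b^o,\C)$. Hence $\alpha$ is injective, and the first assertion follows from \eqref{eq-Tb}.

Now let $b=0$. It suffices to show that $\alpha$ is bijective, which we do by bounding the dimension of its target. By Lemma \ref{lemm-cover}, $\DB^0_Z$ and $\DB^1_Z$ are coherent sheaves extending $\cO_{Z^o}$ and $\Omega^1_{Z^o}$. Lemma \ref{lemm-depth} and \eqref{sss-DB} then give
\begin{align*}
\dim \HH^n(Z^o,\Omega^{\geq n-1})&\leq h^0(Z^o,\Omega^n)+h^1(Z^o,\Omega^{n-1})\\
&=h^n(Z,\DB_Z^0)+h^{n-1}(Z,\DB_Z^1)\\
&=\dim H^n(Z,\C)/F^2.
\end{align*}
The set $\Sigma=Z\setminus Z^o$ has dimension at most $n-3$, so that $H^n(\Sigma,\C)=F^2H^n(\Sigma,\C)$ by \cite[8.2.4]{De3}. It follows that
$$H^n_c(Z^o,\C)/F^2\to H^n(Z,\C)/F^2$$
is surjective. By Poincar\'e duality, the source of this map is dual to $F^{n-1}H^n(Z^o,\C)$, which is the source of $\alpha$.
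\end{proof}

\subsection{The components are linear}
\sss We say that an irreducible component $Q$ of an analytic germ is {\em generically reduced} if the germ is reduced at the general points of $Q$. We always give $Q$ its reduced structure. The next proposition says that the periods along such a component satisfy many linear relations.

\begin{prop}\label{prop-V}
Let $Q$ be a generically reduced irreducible component of the analytic germ $(B,0)$. There exists a $\mu_m$-stable mixed Hodge substructure $V$ of $H^n(Z^o,\Q)$ such that $P(Q)\subset V_{\C,\chi}$ and
$$\dim F^{n-1}V_{\C,\chi}\leq \dim Q.$$
\end{prop}
\begin{proof}
Let $B_1$ be the irreducible component of $B$ of which $Q$ is a branch, and let $B_1^o$ be a dense Zariski open subset of $B_1$ consisting of good points at which $B$ is smooth. If $Q$ is a point, then $B$ is smooth of dimension zero at $0$, and $V=H^n(Z^o,\Q)$ has the required properties by Lemma \ref{lemm-torelli}. We may thus assume that $d=\dim Q>0$.

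We first reduce to a curve. Choose a resolution $\widetilde{B}\to B_1$, a point over $0$ whose germ maps into $Q$, and \'etale coordinates $y_1,\ldots,y_d$ at that point. The local ring of $Q$ embeds in $\C\{y_1,\ldots,y_d\}$. Let $\Lambda$ be the finite-dimensional subspace spanned by the coordinates of $P$ and by a non-zero function that vanishes on the inverse image of $B_1\setminus B_1^o$.

Give the $y_i$ positive weights that are linearly independent over $\Q$. Then $\Lambda$ has a basis whose elements have distinct initial monomials. For nearby rational weights, these monomials remain the unique terms of lowest weight, and their weights remain distinct. Hence there are positive integers $e_i$ such that the substitution $y_i=t^{e_i}$ is injective on $\Lambda$. This substitution defines a morphism from a smooth pointed algebraic curve $(C,c_0)$ to $(B_1,0)$. By construction, the general point of $C$ maps into $B_1^o$, and every linear form on $H$ that vanishes on $P(C,c_0)$ also vanishes on $P(Q)$.

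Let $g:\mathscr{Y}\to C$ be the pullback of $\cZ^o\to B$. Over a small punctured disc around $c_0$, the sheaf $R^ng_*\Q$ is an admissible variation of mixed Hodge structure with fibers $H^n(Z_c^o,\Q)$. Since $g$ is smooth, the nearby cycles of the constant sheaf on $\mathscr{Y}$ are constant. Thus we have a natural $\mu_m$-equivariant map
$$\rho:\psi(R^ng_*\Q)\to H^n(Z^o,\psi\Q)=H^n(Z^o,\Q).$$
It is a morphism of mixed Hodge structures, by \cite{Sai}. Explicitly, factor $g$ as an open immersion $j$ followed by a proper morphism $\bar g$. Nearby cycles of mixed Hodge modules commute with $\bar g_*$, and $\rho$ is induced by the adjunction morphism $\psi j_*\Q\to j_*j^*\psi j_*\Q$. We take for $V$ the image of $\rho$.

Topologically, $\rho$ is obtained by moving a compact deformation retract of $Z^o$ into the nearby fibers and restricting cohomology classes to it. Thus $P(c)$ is the image under $\rho$ of the class of $\theta$ on $Z_c^o$, for all $c\neq c_0$ near $c_0$. By the choice of $C$, we obtain $P(Q)\subset V_{\C,\chi}$.

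The Hodge filtration on the $\chi$-eigenspace of the source of $\rho$ has the same dimensions as that on $H_b$, where $b\in B_1^o$ is the image of a general point of $C$. Since $\rho$ is strict, Lemma \ref{lemm-torelli} and \eqref{sss-B} give
$$\dim F^{n-1}V_{\C,\chi}\leq \dim F^{n-1}H_b\leq \dim T(b)\leq \dim T_bB=\dim Q.\qedhere$$
\end{proof}

\begin{theorem}\label{thm-linear}
Let $X$ be a weak Fano or Calabi--Yau variety of dimension $n\geq3$ that is smooth in codimension two. Assume that $X$ is toroidal or, more generally, that it satisfies {\rm (H)}. Then there exists a closed embedding of analytic germs
$$\Def(X)\hookrightarrow (T^1_X,0)$$
that maps every generically reduced irreducible component of $\Def(X)$ onto a linear subspace. In particular, every smoothing component of $\Def(X)$, with its reduced structure, is smooth.
\end{theorem}
\begin{proof}
Let $H^n(Z^o,\C)=\bigoplus I^{p,q}$ be Deligne's splitting of the mixed Hodge structure \cite{De2}. It is functorial, and $F^{n-1}$ is the sum of the $I^{p,q}$ with $p\geq n-1$. Hence it defines a projection $\sigma:H\to F^{n-1}H$ such that
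$$\sigma(V_{\C,\chi})=F^{n-1}V_{\C,\chi}$$
for every $\mu_m$-stable mixed Hodge substructure $V$. Set
$$\Phi=\sigma\circ(P-P(0)):(B,0)\to (F^{n-1}H,0).$$
The differential of $\Phi$ is bijective by Lemma \ref{lemm-torelli}, so that $\Phi$ is a closed embedding. Let $Q$ be a generically reduced component of $(B,0)$, and take $V$ as in Proposition \ref{prop-V}. Then $\Phi(Q)$ is contained in the vector space $F^{n-1}V_{\C,\chi}$, whose dimension is at most $\dim Q$. Therefore $\Phi(Q)$ is the germ of this vector space.

It remains to pass from $B$ to $\Def(X)$. We use \eqref{eq-product} and the differential of $\Phi$ to identify $F^{n-1}H$ with $T^1_X\oplus\C^r$. Let $\Psi$ be the restriction of $\Phi$ to $\Def(X)\times\{0\}$, followed by the projection to $T^1_X$. Its differential is the identity, and so it is a closed embedding. If $Q'$ is a generically reduced component of $\Def(X)$, then $Q=Q'\times\C^r$ is one of $(B,0)$. We have seen that $Q$ is smooth and that $\Phi(Q)$ is linear. Thus $\Phi(Q)$ coincides with its tangent space $T_0Q'\oplus \C^r$. It follows that $\Psi$ maps $Q'$ into $T_0Q'$, and hence onto it, since $Q'$ is smooth.

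Finally, a smooth small deformation of $X$ is again weak Fano or Calabi--Yau, by Lemma \ref{lemm-L} and semicontinuity. It is unobstructed by Theorem \ref{thm-main}. By openness of versality, every smoothing component of $\Def(X)$ is therefore generically reduced.
\end{proof}

\sss The assumption in codimension three cannot be removed from Theorem \ref{thm-main}. The toric Fano threefolds in \cite{KP} include examples with isolated canonical singularities whose deformation space is reducible. Theorem \ref{thm-linear} applies to them. It shows that, under its hypotheses, the union of the smoothing components can only be singular where two of them meet.

\end{document}
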